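\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\oo}{\mathcal O}
\newcommand{\An}{\mathcal A}
\newcommand{\wA}{\widetilde{\mathcal A}}
\newcommand{\DD}{\mathcal D}
\newcommand{\mi}{\widetilde M}
\newcommand{\eps}{\epsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\hq}{/\!\!/}

\begin{document}

\title[The space of Anosov flows on a $3$-manifold]
{The homotopy type of the space of Anosov flows on a $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

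\maketitle

{\small\noindent
\underline{Abstract} $-$
Let $M$ be a closed $3$-manifold. We prove that two Anosov flows on $M$ are joined by a
path of Anosov flows exactly when they are related by an orbital equivalence isotopic to
the identity, and that every component of the space of Anosov flows is aspherical. The
component of a transitive flow is homotopy equivalent to a circle if the flow is skewed
with orientable foliations, and is contractible otherwise.}

\tableofcontents

\section{Introduction}

Let $M$ be a closed connected $3$-manifold, and let $\An(M)$ be the space of $C^\infty$
Anosov vector fields on $M$, with the $C^\infty$ topology. By structural stability, the two
ends of a path in $\An(M)$ are related by an orbital equivalence isotopic to the identity
(see Section \ref{sub:def} for the definitions).

Does the converse hold? This question is recorded in Potrie's survey \cite{Po}. The
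difficulty is that an orbital equivalence is in general nowhere differentiable, and the
transverse measures that it matches are typically mutually singular. More generally, one
can ask for the homotopy type of $\An(M)$.

Here are the earlier results that we know of. Farrell and Gogolev \cite{FG} showed that the
Anosov diffeomorphisms of $\mathbb T^2$ in a given homotopy class form a space homotopy
equivalent to $\mathbb T^2$, and that connectedness fails in high dimension. For the unit
tangent bundle of a hyperbolic surface, Matsumoto \cite{Mat} proved that $\An(M)$ has
infinitely many components, none of them simply connected. Asaoka \cite{As} used Gibbs
measures to modify the transverse structure of a transitive flow and make it volume
preserving. The closest work is that of Bowden and Massoni \cite{BM}. They proved that
orbitally equivalent oriented Anosov flows are, up to diffeomorphism, homotopic through
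\emph{projectively} Anosov flows, a class in which only a dominated splitting is required.

We answer the question with no assumption of transitivity or orientability. For
$X\in\An(M)$, let $Z(X)$ be the group of homeomorphisms of the orbit space of $X$ that
commute with $\pi_1(M)$ and come from self orbital equivalences (Definition
\ref{def:marking}). The following is Theorem \ref{th:main} below.

\bigskip
\noindent{\bf Main Theorem :}
{\em Let $X\in\An(M)$, and let $\An_X$ be the path component of $X$ in $\An(M)$.
\begin{enumerate}
\item An Anosov vector field $Y$ lies in $\An_X$ if and only if there is an orbital
equivalence from $X$ to $Y$ homotopic to the identity.
\item The universal covering of $\An_X$ is contractible, and $\pi_1(\An_X)\cong Z(X)$.
\item Suppose that $X$ is transitive. If $X$ is skewed and its weak foliations are
transversely orientable, then $\An_X$ is homotopy equivalent to a circle. Otherwise $\An_X$
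is contractible.
\end{enumerate}}
\medskip

Our argument loosely resembles the method by which Barbot and Fenley \cite{BF} count Anosov flows on
circle bundles. They fix one topological model, parametrize its realizations by an
\emph{affine} space, and read the classification from the orbits and stabilizers of a group
of symmetries. Their affine space is discrete: it is the space of coverings along the
fibers of the geodesic flow. We consider the smooth realizations of an
arbitrary topological model. The affine structure now comes from transverse coordinates. A
convex combination of two transverse coordinates that are expanded by the flow is again
expanded by the flow. So the marked realizations should form a contractible space, and all
the topology of $\An_X$ should come from the symmetry group $Z(X)$. For skewed flows this
group is determined in \cite{BF}.

A convex combination of this kind is only Lipschitz, and the new step, which is the core of
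the proof, is to make it smooth. We replace the graph of the orbital equivalence by a family
of submanifolds $N_t\subset M\times M$, defined by three equations (Lemma
\ref{le:equations}). The submanifold $N_0$ is a graph over the first factor and $N_1$ is a
graph over the second. Proposition \ref{pro:estimate} shows that the convex combinations of
the forms defining the weak foliations determine an Anosov flow on every $N_t$.

In Section \ref{sub:circle} we return to circle bundles. If $M$ covers the unit tangent
bundle of a surface of genus $g$ with degree $n$ along the fibers, then $\An(M)$ is homotopy
equivalent to $\ZZ^{2g}\times S^1$. The discrete factor is an integral lift of the affine
space of \cite{BF}. The moduli space of Anosov flows on $M$ has one or two components,
according to the parity of $n$, and we compute their homotopy types.

\section{Background}

Throughout, $M$ carries an Anosov flow and a fixed Riemannian metric. We write $\mi$ for its
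universal covering, which is homeomorphic to $\RR^3$, and $\pi$ for the group of deck
transformations. Lifts of vector fields and foliations to $\mi$ keep their names.

\subsection{Anosov flows $-$ definitions}\label{sub:def}

A nonsingular vector field $X$, with flow $X^s$, is \emph{Anosov} if there is an invariant
splitting $TM=\RR X\oplus E^{ss}\oplus E^{uu}$ such that $E^{ss}$ is uniformly contracted
and $E^{uu}$ is uniformly expanded. The \emph{weak bundles} $E^s=\RR X\oplus E^{ss}$ and
$E^u=\RR X\oplus E^{uu}$ are tangent to the \emph{weak foliations}. An \emph{orbital
equivalence} from $X$ to $Y$ is a homeomorphism taking oriented orbits of $X$ to oriented
orbits of $Y$. It takes weak stable leaves to weak stable leaves, and likewise for unstable
leaves. The set $\An(M)$ is open in the Fr\'echet space of vector fields.

The \emph{Fr\'echet distance} between two curves $c,c':\RR\to\mi$ is the infimum of
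$\sup_s d(c(s),c'(\phi(s)))$ over increasing homeomorphisms $\phi$ of $\RR$. We use the
following classical facts.

\begin{theorem}\label{th:classical}
Let $X\in\An(M)$.
\begin{enumerate}
\item[(a)] The weak bundles are $C^1$, and depend continuously on $X$ in the $C^1$ topology.
\item[(b)] For $X'$ near $X$ there is an orbital equivalence $k_{X'}$ from $X$ to $X'$,
depending continuously on $X'$ in the $C^0$ topology, with $k_X=\mathrm{id}$.
\item[(c)] There is $e>0$ such that two orbits of $X$ in $\mi$ at Fr\'echet distance at most
$e$ coincide.
\item[(d)] For every $e'>0$ there is $\delta>0$ such that every $C^1$ curve $c:\RR\to\mi$
with $|\dot c-X|<\delta$ is at Fr\'echet distance less than $e'$ from an orbit.
\end{enumerate}
\end{theorem}

Items (b), (c) and (d) are structural stability, expansivity and shadowing; see \cite{FH},
and \cite{LMM} for the dependence on $X'$. Item (a) is special to dimension three and comes
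from the $C^r$ section theorem \cite[\S 3]{HPS}. If $\lambda_s<1<\lambda_u$ are the rates
along an orbit segment, the graph transform for $E^u$ contracts by $\lambda_s/\lambda_u$,
while the inverse flow expands by at most about $1/\lambda_s$. The product is
$1/\lambda_u<1$. So the bundle and its derivative are attracting fixed points of fiber
contractions that vary continuously with $X$.

\begin{lemma}\label{le:forms}
Let $Y_p$ be a continuous family in $\An(M)$ with compact parameter space, and coorient its
weak foliations in $\mi$ continuously in $p$. There are $C^1$ forms $\alpha,\beta$ on $\mi$
with cooriented kernels $E^s,E^u$, which are $\pi$-invariant up to sign, and continuous
forms $\eta,\eta'$ on $M$, such that
$$d\alpha=\eta\wedge\alpha,\qquad d\beta=\eta'\wedge\beta,\qquad \eta(Y_p)>0>\eta'(Y_p).$$
The forms $\alpha,\beta$ are continuous in $p$ for the $C^1$ topology, and $\eta,\eta'$ for
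the $C^0$ topology.
\end{lemma}

\begin{proof}
Let $\alpha_*$ be the unit form with cooriented kernel $E^s$. For $L$ large, uniformly in
$p$, we have $(Y_p^L)^*\alpha_*=J\alpha_*$ with $J>1$. Put
$\alpha=\int_0^L(Y_p^s)^*\alpha_*\,ds$. This is a positive multiple of $\alpha_*$, and so is
its Lie derivative $(J-1)\alpha_*$. Since $E^s$ is integrable, $d\alpha=\eta\wedge\alpha$
with $\eta=-\iota_Vd\alpha$, where $V$ is orthogonal to $E^s$ and $\alpha(V)=1$. The Lie
derivative of $\alpha$ is $\iota_{Y_p}d\alpha=\eta(Y_p)\alpha$, so $\eta(Y_p)>0$. For
$\beta$, reverse time. Continuity in $p$ follows from Theorem \ref{th:classical}(a).
\end{proof}

To recognize Anosov flows we use the quadratic form criterion of Lewowicz and Wojtkowski.

\begin{theorem}[\cite{Le,Wo}]\label{th:cone}
Let $Z$ be a smooth nonsingular vector field on a closed $3$-manifold $N$. Suppose that
$TN/\RR Z$ carries a smooth quadratic form of signature $(1,1)$ whose Lie derivative along
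$Z$ is positive definite. Then $Z$ is Anosov.
\end{theorem}

We apply it to $a^2-b^2$, where $a,b$ are independent $1$-forms that vanish on $Z$. The Lie
derivative is then $2(a\cdot\iota_Zda-b\cdot\iota_Zdb)$. Descriptions of Anosov flows by
inequalities on pairs of $1$-forms go back to Mitsumatsu \cite{Mi}; see also \cite{Ho,Mas}.

\subsection{Orbit spaces and markings}

The orbit space $\oo(X)$ of $X$ in $\mi$ is a plane on which $\pi$ acts faithfully, and
$\mi\to\oo(X)$ is a principal $\RR$-bundle \cite{Ba,Fe}. From now on we fix $X\in\An(M)$.

\begin{define}\label{def:marking}
A \emph{marking} of $Y\in\An(M)$ is a homeomorphism $m:\oo(X)\to\oo(Y)$ induced by a
homeomorphism of $\mi$ that commutes with $\pi$ and takes oriented orbits of $X$ to oriented
orbits of $Y$. We denote by $\wA$ the set of marked Anosov vector fields $(Y,m)$, and by
$Z(X)$ the group of markings of $X$ itself.
\end{define}

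Since $M$ is aspherical, $Y$ has a marking if and only if there is an orbital equivalence
from $X$ to $Y$ homotopic to the identity. By Theorem \ref{th:classical}(b), a marking of
$Y$ continues to nearby vector fields. By (c), the continuation does not depend on choices.
This makes $\wA$ a regular covering, with group $Z(X)$, of an open and closed subset of
$\An(M)$.

Recall that $X$ is \emph{skewed} if the leaf spaces of its weak foliations in $\mi$ are
lines and $X$ is not orbitally equivalent to a suspension. The orbit space is then a
diagonal band, with a canonical homeomorphism $\zeta$ of infinite order that exchanges the
two foliations. A deck transformation commutes with $\zeta$ if it preserves the orientations
of the leaf spaces, and conjugates $\zeta$ to $\zeta^{-1}$ otherwise
\cite[Remark 2.5]{BF}.

\begin{proposition}\label{pro:Z}
Let $X$ be transitive. If $X$ is skewed with transversely orientable weak foliations, then
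$Z(X)=\langle\zeta^2\rangle\cong\ZZ$. Otherwise $Z(X)$ is trivial.
\end{proposition}

\begin{proof}
If $X$ is not skewed, the group is trivial by the theorem of Barthelm\'e and Gogolev
\cite{BG}: a self orbital equivalence homotopic to the identity only slides points along
their orbits. If $X$ is skewed, then $Z(X)\subset\langle\zeta^2\rangle$ by
\cite[Corollary 2.8]{BF}. In the orientable case, $\zeta^2$ commutes with $\pi$ and preserves
both foliations, so it is a marking by \cite[Th\'eor\`eme 3.4]{Ba}. In the other case, no
nontrivial power of $\zeta$ commutes with $\pi$.
\end{proof}

\subsection{The diffeomorphism group}

Let $\DD$ be the group of diffeomorphisms of $\mi$ that commute with $\pi$. It acts
continuously on $\wA$ by $f\cdot(Y,m)=(f_*Y,f\circ m)$.

\begin{theorem}\label{th:smale}
The inclusion of $\Diff(M)$ in the space of self homotopy equivalences of $M$ is a weak
homotopy equivalence. In particular $\DD$ is weakly contractible.
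\end{theorem}

The manifold $M$ is aspherical and $\pi$ has exponential growth. By geometrization, $M$ is
Haken, hyperbolic, or Seifert fibered over a hyperbolic orbifold. In these three cases the
first statement is contained respectively in \cite{Ha1,Iv,Ha2}, in \cite{Ga}, and in
\cite{MS} together with the results on $\pi_0$ recalled there. It implies that $\DD$ is
weakly equivalent to the space of all continuous maps $\mi\to\mi$ commuting with $\pi$. That
space is contractible because $\mi$ is.

\section{Interpolating between orbitally equivalent Anosov flows}

In this section $P$ is a closed smooth manifold, and $p\mapsto(Y_p,m_p)$ is a continuous map
$P\to\wA$ such that $Y_p$ is smooth in $p$. For part (1) of the Main Theorem one can take
$P$ to be a point. Points of $M\times M$ are written $(x,y)$, and tangent vectors
$v=(v_0,v_1)$. The index $0$ refers to $X_0=X$ on the first factor, and the index $1$ to
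$X_1=Y_p$ on the second. The differential $d$ is always taken with $p$ fixed.

\subsection{An equation along the orbits}

\begin{lemma}\label{le:time}
There is a continuous family of orbital equivalences $h_p$ from $X$ to $Y_p$, with lifts
$\tilde h_p$ inducing $m_p$, and a smooth function $T$ defined near
$$\Lambda=\{(p,x,h_p(x))\}\subset P\times M\times M,$$
such that $T=0$ on $\Lambda$ and $dT(X,0)<0<dT(0,Y_p)$.
\end{lemma}

\begin{proof}
Locally in $p$, a continuous family $\tilde h_p$ is given by Theorem \ref{th:classical}(b).
Two lifts inducing the same marking send each orbit in $\mi$ to the same orbit, which is an
affine line for the time parameter. A convex combination of increasing homeomorphisms onto
an affine line is again one. So a partition of unity on $P$ gives a global family.

Write $h_p(X^sx)=Y_p^{u(s,x)}h_p(x)$, and replace $h_p(x)$ by $Y_p^{\bar u(x)}h_p(x)$ with
$\bar u(x)=\int_0^1u(s,x)\,ds$. The new map is differentiable along orbits, and sends $X$ to
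$u(1,x)Y_p$, a continuous positive multiple of $Y_p$.

Take a smooth partition of unity $(\chi_k)$ on $P\times M$ with small supports. For each $k$
choose a smooth function $\tau_k$, defined near the points $h_p(x)$ with
$(p,x)\in\operatorname{supp}\chi_k$, such that $d\tau_k(Y_p)>0$ for these $p$. The function
$\tau_k(h_p(x))$ is continuous and has a continuous positive derivative along $X$.
Convolution in a flow box gives a smooth function $\sigma_k(p,x)$ that approximates both the
function and this derivative. Put
$$T(p,x,y)=\sum_k\chi_k(p,x)\big(\tau_k(y)-\sigma_k(p,x)\big).$$
Near $\Lambda$ the derivative $dT(0,Y_p)$ is bounded below by a positive constant, and
$$dT(X,0)=-\sum_k\chi_k\,d\sigma_k(X)+\sum_k d\chi_k(X)\big(\tau_k(y)-\sigma_k\big).$$
This is negative on a neighborhood of $\Lambda$ that does not depend on the $\sigma_k$, once
the approximations are good enough. Moreover $T$ is as small as we wish on $\Lambda$. Hence
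there is a unique small $s=s(p,x)$ with $T(p,x,Y_p^sh_p(x))=0$, and it is continuous. By the
two inequalities and the implicit function theorem, $x\mapsto Y_p^{s(p,x)}h_p(x)$ is
increasing along orbits. We take it as the new $h_p$.
\end{proof}

Coorient the weak foliations of $X$ in $\mi$, and transport the coorientations to $Y_p$ by
$\tilde h_p$. Lemma \ref{le:forms} gives forms $\alpha_i,\beta_i,\eta_i,\eta_i'$ for
$i=0,1$. Choose also smooth forms $\theta_i$ with $\theta_i(X_i)=1$. We regard all of them as
forms on $M\times M$. Near $\Lambda$, the forms $\alpha_0,\alpha_1$ are well defined up to a
\emph{common} sign, and so are $\beta_0,\beta_1$. The function $G_t$ constructed below
changes sign with the $\alpha_i$, and $H_t$ with the $\beta_i$. None of our conditions is
affected by these signs, and we do not mention them again.

\subsection{Two transverse equations}

For $t\in[0,1]$ we put
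$$w_0=1-t,\qquad w_1=t,\qquad \|v\|_t=w_0|v_0|+w_1|v_1|.$$
The orbital equivalence is monotone transversely to each weak foliation, and a monotone
function of one variable can be smoothed by convolution. This observation is also the
starting point of \cite{BM}. Here we do not assemble the local smoothings into a map. We
assemble them into equations, and let the equations depend on $t$ so that the errors are
small for $\|\cdot\|_t$.

\begin{lemma}\label{le:equations}
There are $c>0$ and a compact neighborhood $W$ of $\Lambda$ with the following property. For
every $\delta>0$ there are functions $G_t,H_t$ on $W$, of class $C^1$ in $(x,y)$ and
continuous in $(p,t)$ for the $C^1$ topology, such that the sets
$$N_{p,t}=\{(x,y)\;|\;(p,x,y)\in W,\ G_t=H_t=T=0\}$$
satisfy:
\begin{enumerate}
\item[(i)] $N_{p,t}$ is contained in the $\delta$-neighborhood of the graph of $h_p$;
\item[(ii)] at every point of $N_{p,t}$,
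$$dG_t=A_1\alpha_1-A_0\alpha_0+E,\qquad dH_t=B_1\beta_1-B_0\beta_0+E',$$
where $A_1,B_1\geq cw_0$, $\ A_0,B_0\geq cw_1$, and $|E(v)|,|E'(v)|\leq\delta\|v\|_t$ for
all $v$;
\item[(iii)] the first projection $\pr_0:N_{p,0}\to M$ and the second projection
$\pr_1:N_{p,1}\to M$ are bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $P\times M$ by finitely many small open sets $P_k\times U_k$. Here $U_k$ is a box of
the weak stable foliation of $X$, with a $C^1$ transverse coordinate $\xi_k$. If the sets are
small enough, there is an open set containing the closure of
$\bigcup_{p\in P_k}h_p(U_k)$ on which the weak stable foliation of each $Y_p$, $p\in P_k$,
has a transverse coordinate $\xi'_{k,p}$. By Theorem \ref{th:classical}(a), we can take it
$C^1$ and continuous in $p$ for the $C^1$ topology. We choose $d\xi_k$ and $d\xi'_{k,p}$ to
be positive multiples of $\alpha_0$ and $\alpha_1$. Then
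$$\xi'_{k,p}\circ h_p=f_{k,p}\circ\xi_k\quad\text{on }U_k,$$
where $f_{k,p}$ is a continuous increasing function of one variable. Let $f^\eps_{k,p}$ be
its convolution with a nonnegative bump function of width $\eps$ and integral $1$. It is
smooth and nondecreasing, and tends to $f^0_{k,p}=f_{k,p}$ locally uniformly as $\eps\to0$.
With a subordinate smooth partition of unity $(\chi_k)$, put
$$G^0(p,x,y)=\sum_k\chi_k(p,x)\Big(\xi'_{k,p}(y)-f^\eps_{k,p}(\xi_k(x))\Big).$$
This is defined on $W=\{d(y,h_p(x))\leq r\}$ for a small $r>0$. Its differential is
$$dG^0=\sum_k\chi_k\,d\xi'_{k,p}\;-\;\sum_k\chi_k\,(f^\eps_{k,p})'\,d\xi_k
\;+\;\sum_k\Big(\xi'_{k,p}(y)-f^\eps_{k,p}(\xi_k(x))\Big)d\chi_k .$$
The first sum is a multiple of $\alpha_1$, with coefficient at least some $c>0$ independent
of $\eps$. The second sum is a nonnegative multiple of $\alpha_0$. The third sum depends only
on $v_0$, and its coefficients tend to $0$ uniformly as $\eps$ and $d(y,h_p(x))$ tend to $0$.

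Now exchange the roles of the two factors, use $h_p^{-1}$ instead of $h_p$, and change the
overall sign. We get a function $G^1$, built with a partition of unity in $(p,y)$. Its
differential is a nonnegative multiple of $\alpha_1$, minus a multiple of $\alpha_0$ with
coefficient at least $c$, plus a small term that depends only on $v_1$. Put
$$G_t=w_0G^0+w_1G^1,$$
and define $H_t$ in the same way from the weak unstable foliations.

Consider these formulas with $\eps=0$. If $r$ is small, every bracket in $G^0$ and in $G^1$
is positive, zero or negative according to whether $y$ lies above, on or below the local weak
stable leaf through $h_p(x)$. The same is then true of $G_t$. So $G_t=H_t=0$ exactly when $y$
lies on a short orbit segment through $h_p(x)$. On this segment $T$ vanishes only at
$h_p(x)$. Thus for $\eps=0$ the common zero set of $G_t,H_t,T$ is $\Lambda$, for every $t$.
By compactness and uniform convergence, the sets $N_{p,t}$ approach the graph of $h_p$
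uniformly as $\eps\to0$. This proves (i) for small $\eps$, and (ii) follows from the
description of $dG^0$ and $dG^1$.

For (iii), fix $(p,x)$ and consider $y\mapsto(G_0,H_0,T)(p,x,y)$. This map differs from the
same map with $\eps=0$ by a constant vector, which tends to $0$ uniformly with $\eps$. The
map with $\eps=0$ is $C^1$ in $y$ and vanishes at $h_p(x)$. Its derivative there is
triangular with positive diagonal in the coframe $(\alpha_1,\beta_1,\theta_1)$. By the inverse
function theorem with compact parameters, for small $\eps$ there is exactly one zero in a ball
of fixed radius around $h_p(x)$. By (i) there is no other zero. The case $t=1$ is symmetric.
\end{proof}

We have no upper bound on the coefficients $A_i,B_i$, and none is needed.

\subsection{The interpolated flows}

Consider the convex combinations
$$a=w_0\alpha_0+w_1\alpha_1,\qquad b=w_0\beta_0+w_1\beta_1 .$$
From now on $C$ denotes positive constants that depend only on $c$, $T$ and the forms chosen
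above. In particular they do not depend on $\delta$, $p$ or $t$. The same applies to the
constants implicit in $O(\cdot)$.

\begin{proposition}\label{pro:estimate}
If $\delta$ is small enough, the following hold for all $(p,t)$, with $N=N_{p,t}$.
\begin{enumerate}
\item The forms $dG_t,dH_t,dT$ are independent along $N$. So $N$ is a closed
$3$-dimensional $C^1$ submanifold.
\item The forms $a,b$ are independent on $TN$. Their common kernel is spanned by a vector
field $Z=(Z_0,Z_1)$ with $w_0\theta_0(Z)+w_1\theta_1(Z)=1$, and for $i=0,1$,
$$1/C<\theta_i(Z)<C,\qquad |Z_i-\theta_i(Z)X_i|<C\delta .$$
\item The quadratic form $a\cdot\iota_Zda-b\cdot\iota_Zdb$ is positive definite on
$TN/\RR Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
The hypotheses are symmetric in the two factors, so we may assume $t\leq1/2$. Fix a point of
$N$, and let $V$ be the common kernel of $dG_t,dH_t,dT$ at this point. All vectors $v$ below
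lie in $V$.

\medskip
\noindent{\bf Step 1: the transverse forms.}
On $V$ we have the two equations
$$A_1\alpha_1-A_0\alpha_0=-E,\qquad w_0\alpha_0+w_1\alpha_1=a .$$
Put $D=w_0A_1+w_1A_0$. By Lemma \ref{le:equations}(ii), $D\geq c(w_0^2+w_1^2)\geq c/2$.
Solving the system gives
$$\alpha_0=\frac{A_1a+w_1E}{D},\qquad \alpha_1=\frac{A_0a-w_0E}{D}.$$
The same computation applies to the $\beta_i$. Hence there are numbers
$\lambda_i,\mu_i\geq0$ with $w_0\lambda_0+w_1\lambda_1=w_0\mu_0+w_1\mu_1=1$ such that
\begin{equation}\label{eq:ab}
\alpha_i(v)=\lambda_i\,a(v)+O(\delta\|v\|_t),\qquad
\beta_i(v)=\mu_i\,b(v)+O(\delta\|v\|_t).
\end{equation}

\noindent{\bf Step 2: a coframe.}
Expand $dT$ in the coframes $(\alpha_i,\beta_i,\theta_i)$ of the two factors. The coefficient
of $\theta_i$ is the derivative of $T$ along $X_i$. By Lemma \ref{le:time}, the equation
$dT(v)=0$ therefore reads
\begin{equation}\label{eq:theta}
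\theta_1(v)=\kappa\,\theta_0(v)+O\Big(\sum_{j=0,1}\big(|\alpha_j(v)|+|\beta_j(v)|\big)\Big),
\qquad 1/C\leq\kappa\leq C .
\end{equation}
Since $w_i\lambda_i\leq1$ and $w_i\mu_i\leq1$, equation \eqref{eq:ab} gives
$$w_i\big(|\alpha_i(v)|+|\beta_i(v)|\big)\leq|a(v)|+|b(v)|+C\delta\|v\|_t .$$
We have $w_1\leq w_j$ for $j=0,1$. So by \eqref{eq:theta}, $w_1|\theta_1(v)|$ is at most a
constant times $|\theta_0(v)|+|a(v)|+|b(v)|+\delta\|v\|_t$. Add these bounds and absorb the
terms in $\delta\|v\|_t$. For small $\delta$ we obtain
\begin{equation}\label{eq:norm}
\|v\|_t\leq C\big(|a(v)|+|b(v)|+|\theta_0(v)|\big).
\end{equation}
If $a,b,\theta_0$ all vanish on $v$, then $\|v\|_t=0$. By \eqref{eq:ab} and \eqref{eq:theta}
all six forms $\alpha_i,\beta_i,\theta_i$ vanish on $v$, so $v=0$. This is valid also for
$t=0$. Hence $\dim V\leq3$. As $V$ is defined by three equations in dimension six, the
equations are independent and $(a,b,\theta_0)$ is a coframe of $V=TN$. By Lemma
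\ref{le:equations}(i), $N$ stays away from the boundary of $W$. This proves (1).

\medskip
\noindent{\bf Step 3: the vector field.}
Let $Z\in V$ satisfy $a(Z)=b(Z)=0$ and $\theta_0(Z)=1$. Then $\|Z\|_t\leq C$ by
\eqref{eq:norm}. Equations \eqref{eq:ab} and \eqref{eq:theta} give
\begin{equation}\label{eq:Z}
\alpha_i(Z)=O(\delta),\qquad\beta_i(Z)=O(\delta),\qquad\theta_1(Z)=\kappa+O(\delta).
\end{equation}
This proves (2), after multiplying $Z$ by a factor between $1/C$ and $C$. It also gives
$\eta_i(Z)=\theta_i(Z)\,\eta_i(X_i)+O(\delta)$, and the same for $\eta'_i$. So for small
$\delta$,
\begin{equation}\label{eq:eta}
1/C\leq\eta_i(Z)\leq C,\qquad -C\leq\eta_i'(Z)\leq-1/C .
\end{equation}

\noindent{\bf Step 4: hyperbolicity.}
Since $da=\sum_iw_i\,\eta_i\wedge\alpha_i$, we have
$$da(Z,v)=\sum_i\eta_i(Z)\,w_i\alpha_i(v)-\sum_i\alpha_i(Z)\,w_i\eta_i(v).$$
We have $|w_i\eta_i(v)|\leq C\|v\|_t$, so the second sum is $O(\delta\|v\|_t)$ by
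\eqref{eq:Z}. By \eqref{eq:ab}, the first sum is $\rho\,a(v)+O(\delta\|v\|_t)$, where
$\rho=\sum_iw_i\lambda_i\,\eta_i(Z)$. The number $\rho$ is a convex combination of
$\eta_0(Z)$ and $\eta_1(Z)$, so $\rho\geq1/C$ by \eqref{eq:eta}. In the same way,
$db(Z,v)=-\rho'\,b(v)+O(\delta\|v\|_t)$ with $\rho'\geq1/C$.

Represent a class in $TN/\RR Z$ by a vector $v$ with $\theta_0(v)=0$. By \eqref{eq:norm},
$\|v\|_t\leq C(|a(v)|+|b(v)|)$. Therefore
$$a(v)\,da(Z,v)-b(v)\,db(Z,v)\geq\Big(\frac1C-C\delta\Big)\big(a(v)^2+b(v)^2\big).$$
This proves (3).
\end{proof}

\subsection{Contracting a family of marked flows}

\begin{proposition}\label{pro:contract}
The map $p\mapsto(Y_p,m_p)$ is homotopic in $\wA$ to the constant map $(X,\mathrm{id})$.
\end{proposition}

\begin{proof}
Let $e$ be the constant of Theorem \ref{th:classical}(c) for $X$. Fix $\delta$ so small that
Proposition \ref{pro:estimate} applies and the following two conditions hold.
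\begin{enumerate}
\item[(A)] For $(x,y)\in N_{p,t}$, we have $d(x,h_p^{-1}(y))<e/4$, and the same holds for the
lifts near the graph of $\tilde h_p$.
\item[(B)] Every $C^1$ curve in $\mi$ whose velocity satisfies the bounds on $Z_0$ in
Proposition \ref{pro:estimate}(2) is at Fr\'echet distance less than $e/4$ from an orbit of
$X$.
\end{enumerate}
Condition (A) follows from Lemma \ref{le:equations}(i). Condition (B) follows from Theorem
\ref{th:classical}(d), after a change of parameter.

\medskip
\noindent{\bf Smoothing.}
The projection $\pr_0:N_{p,0}\to M$ is an immersion, since $(a,b,\theta_0)$ is a coframe of
$N_{p,0}$ pulled back from the first factor. By Lemma \ref{le:equations}(iii) it is a $C^1$
diffeomorphism. The same holds for $\pr_1:N_{p,1}\to M$.

Approximate $G_t,H_t,\alpha_i,\beta_i$, in the $C^1$ topology in $(x,y)$ and uniformly in
$(p,t)$, by objects that are smooth in all the variables. We keep $\alpha_i$ and $\beta_i$
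pulled back from the $i$-th factor. We also keep them zero on $X_i$, by subtracting
$C^1$-small multiples of $\theta_i$. The conclusions of Proposition \ref{pro:estimate} are
open conditions on the $1$-jets of these data along a compact set, so they persist. So do
(A) and the fact that the two projections are diffeomorphisms. We keep the same notation.

Now $N_{p,t}$ and its vector field $Z_{p,t}$ are smooth, and $Z_{p,t}$ is Anosov by Theorem
\ref{th:cone}. For $t=0$ we have $a=\alpha_0$ and $b=\beta_0$, so $\pr_0$ takes $Z_{p,0}$ to
$X$. In the same way $\pr_1$ takes $Z_{p,1}$ to $Y_p$.

\medskip
\noindent{\bf A homotopy in $\An(M)$.}
The manifolds $N_{p,t}$ are the fibers of a proper submersion onto $P\times[0,1]$. By
Ehresmann's theorem there is a smooth family of diffeomorphisms $\Psi_{p,t}:M\to N_{p,t}$
with $\pr_0\circ\Psi_{p,0}=\mathrm{id}$. Lift $N_{p,t}$ to a submanifold of $\mi\times\mi$
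near the graph of $\tilde h_p$. It is invariant under the diagonal action of $\pi$. Lift
$\Psi_{p,t}$ to an equivariant family $\widetilde\Psi_{p,t}$ with
$\pr_0\circ\widetilde\Psi_{p,0}=\mathrm{id}$. Put
$$X_{p,t}=\Psi_{p,t}^*Z_{p,t}\in\An(M),\qquad f_p=\pr_1\circ\widetilde\Psi_{p,1}\in\DD .$$
Then $X_{p,0}=X$ and $(f_p)_*X_{p,1}=Y_p$. Lift this homotopy to $\wA$, starting from
$(X,\mathrm{id})$, and call $m_{p,t}$ the resulting marking of $X_{p,t}$.

\medskip
\noindent{\bf Claim: $f_p\circ m_{p,1}=m_p$.}
\medskip

Fix $p$ and an orbit $o\in\oo(X)$, and consider the curves
$$c_t=\pr_0\circ\widetilde\Psi_{p,t}\big(m_{p,t}(o)\big)\subset\mi .$$
By (B), $c_t$ is at distance less than $e/4$ from an orbit $o_t$ of $X$, which is unique by
the choice of $e$. By Theorem \ref{th:classical}(b), $c_t$ is continuous in $t$ for the
Fr\'echet distance. Hence $o_t$ is locally constant, and $o_t=o$ for all $t$ because
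$c_0=o$.

The set $f_p(m_{p,1}(o))$ is an orbit of $Y_p$. By (A), its image under $\tilde h_p^{-1}$ is
an orbit of $X$ at distance at most $e/4$ from $c_1$, hence at most $e/2$ from $o$. So this
image is $o$, and the Claim is proved.

\medskip
By the Claim, the constant map is homotopic in $\wA$ to $p\mapsto f_p^{-1}\cdot(Y_p,m_p)$.
By Theorem \ref{th:smale}, the map $p\mapsto f_p^{-1}$ is homotopic in $\DD$ to the constant
map equal to the identity. The proposition follows.
\end{proof}

\section{Computing the homotopy type of the space of Anosov flows}

\subsection{The general case}

\begin{theorem}\label{th:main}
Let $X\in\An(M)$. The space $\wA$ of marked Anosov vector fields is contractible, and the
following hold.
\begin{enumerate}
\item A vector field $Y\in\An(M)$ lies in the path component $\An_X$ of $X$ if and only if
there is an orbital equivalence from $X$ to $Y$ homotopic to the identity.
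\item $\wA$ is the universal covering of $\An_X$, and $\pi_1(\An_X)\cong Z(X)$.
\item Suppose that $X$ is transitive. If $X$ is skewed with transversely orientable weak
foliations, then $\An_X$ is homotopy equivalent to a circle. Otherwise $\An_X$ is
contractible.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\An(M)$ is open in the space of vector fields, every continuous map $P\to\wA$ can be
deformed so that $Y_p$ is smooth in $p$. Apply Proposition \ref{pro:contract} when $P$ is a
point and when $P$ is a sphere. It shows that $\wA$ is path connected and that all its
homotopy groups vanish. Open subsets of Fr\'echet spaces have the homotopy type of CW
complexes \cite{Pa}, and so do their coverings. Hence $\wA$ is contractible.

The image of $\wA$ in $\An(M)$ is open, closed and path connected, so it is $\An_X$. This
proves (1) and (2). Item (3) follows from (2) and Proposition \ref{pro:Z}.
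\end{proof}

By structural stability, the orbital equivalence in (1) can then be chosen isotopic to the
identity.

Let $\mathcal M(M)=\An(M)\hq\Diff(M)$ be the homotopy quotient. This \emph{moduli space}
classifies smooth bundles with fiber $M$ that carry a fiberwise Anosov vector field. Let
$\widehat G(X)$ be the group of homeomorphisms of $\oo(X)$ induced by lifts of arbitrary self
orbital equivalences of $X$, and put $G(X)=\widehat G(X)/\pi$. This is the group of self
orbital equivalences modulo sliding along the orbits.

\begin{corollary}\label{cor:moduli}
The components of $\mathcal M(M)$ correspond bijectively to the orbital equivalence classes
of Anosov flows on $M$. The component of $X$ is a $K(G(X),1)$.
\end{corollary}

\begin{proof}
Let $\widehat\An$ be the space of pairs $(Y,m)$, where $m:\oo(X)\to\oo(Y)$ is induced by a
lift of an arbitrary orbital equivalence. Let $\widehat\DD$ be the group of all lifts of
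diffeomorphisms of $M$. The subgroup $\pi\subset\widehat\DD$ acts freely on $\widehat\An$.
The quotient $\widehat\An/\pi$ is a $\Diff(M)$-equivariant regular covering, with group
$G(X)$, of the set of vector fields orbitally equivalent to $X$. This set is open and closed
in $\An(M)$.

Both $\widehat\An$ and $\widehat\DD$ map to $\operatorname{Aut}(\pi)$, equivariantly, and the
second map is onto by Theorem \ref{th:smale}. The fibers over the identity are $\wA$ and
$\DD$. Hence
$$(\widehat\An/\pi)\hq\Diff(M)\;\simeq\;\widehat\An\hq\widehat\DD\;\simeq\;\wA\hq\DD .$$
The last space is weakly contractible by Theorems \ref{th:main} and \ref{th:smale}.
\end{proof}

\subsection{Circle bundles}\label{sub:circle}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, and let $M$ be a covering of
degree $n$ along the fibers of $T^1\Sigma$. As in \cite{BF}, we write
$\bar\Gamma=\pi_1(\Sigma)$ and
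$\widetilde\Gamma=\pi_1(T^1\Sigma)\subset\widetilde{\mathrm{PSL}}(2,\RR)$, and $h$ for the
generator of the center of $\widetilde\Gamma$. For $\bar\gamma\in\bar\Gamma$, the element
$\sigma_0(\bar\gamma)\in\widetilde\Gamma$ is the lift with a fixed point in
$\widetilde{\RR P}^1$. The set $\mathfrak G_n$ consists of the subgroups of index $n$ of
$\widetilde\Gamma$ that project onto $\bar\Gamma$. It is an affine space over
$H^1(\Sigma;\ZZ/n\ZZ)$, on which $\Mod^\pm(\Sigma)$ acts affinely. Let $z\in\pi$ be the class
of the fiber that maps to $h^n$.

Let $Y\in\An(M)$. By Ghys' theorem \cite{Gh}, $Y$ is orbitally equivalent to the lifted
geodesic flow on $\iota(\pi)\backslash\widetilde{\mathrm{PSL}}(2,\RR)$, by a homeomorphism
inducing an injection $\iota:\pi\to\widetilde\Gamma$ with image in $\mathfrak G_n$. Every
automorphism of $\bar\Gamma$ is induced by a self orbital equivalence of the geodesic flow
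\cite[Proposition 3.11]{BF}. So we may assume that $\iota$ induces the identity on
$\bar\Gamma$. Comparing Euler numbers then gives $\iota(z)=h^n$. Define
$\nu_Y:\pi\to\ZZ$ by
$$\iota(\gamma)=\sigma_0(\bar\gamma)\,h^{\nu_Y(\gamma)} .$$
For $\bar\gamma\neq1$, the integer $\nu_Y(\gamma)$ is the unique $k$ such that
$\gamma^nz^{-k}$ fixes an orbit of $Y$ in $\mi$. So $\nu_Y$ depends only on $Y$. Its
reduction modulo $n$ is the coordinate of $\iota(\pi)\in\mathfrak G_n$ used in
\cite[\S 4]{BF}. Fix elements $\gamma_1,\dots,\gamma_{2g}$ of $\pi$ that project to standard
generators of $\bar\Gamma$.

\begin{theorem}\label{th:circle}
Let $M$ be as above.
\begin{enumerate}
\item The map $Y\mapsto(\nu_Y(\gamma_1),\dots,\nu_Y(\gamma_{2g}))$ is a bijection from the
set of components of $\An(M)$ to $\ZZ^{2g}$. Each component is homotopy equivalent to a
circle.
\item The moduli space $\mathcal M(M)$ has one component if $n$ is odd, and two if $n$ is
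even. The component of $Y$ is a $K(G,1)$, where
$$1\to\ZZ/n\ZZ\to G\to\operatorname{Stab}_{\Mod^\pm(\Sigma)}\big(\iota(\pi)\big)\to1 .$$
\end{enumerate}
\end{theorem}

\begin{proof}
Two injections $\iota,\iota'$ inducing the identity on $\bar\Gamma$ satisfy
$\iota'(\gamma)=\iota(\gamma)h^{\lambda(\bar\gamma)}$ for some
$\lambda\in H^1(\Sigma;\ZZ)$, and every $\lambda$ occurs. The corresponding functions $\nu$
differ by $\lambda$. Each $\iota'$ is realized by an Anosov flow on $M$, by Theorem
\ref{th:smale}. So the map in (1) is onto.

The description of $\nu_Y$ by fixed orbits shows that it is invariant under orbital
equivalences homotopic to the identity. Conversely, if $\nu_Y$ and $\nu_{Y'}$ agree on the
$\gamma_j$, then $\iota=\iota'$. So there is an orbital equivalence from $Y$ to $Y'$ inducing
the identity on $\pi$, and it is homotopic to the identity; compare
\cite[Corollary 3.15]{BF}. All these flows are skewed with transversely orientable
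foliations. Item (1) now follows from Theorem \ref{th:main}.

By \cite[Proposition 3.17]{BF}, the orbital equivalence classes on $M$ are the orbits of the
affine action of $\Mod^\pm(\Sigma)$ on $\mathfrak G_n$. The Dehn twist computation of
\cite[Theorem 4.5]{BF} gives one orbit for odd $n$ and two for even $n$. By Corollary
\ref{cor:moduli}, it remains to identify $G=G(Y)$.

An element of $\widehat G(Y)$ induces an automorphism of $\bar\Gamma$. By the proof of
\cite[Proposition 3.17]{BF}, if this automorphism is trivial, the element is a power of $h$.
Since $\pi$ contains exactly the powers of $h^n$, the kernel of $G\to\Mod^\pm(\Sigma)$ is
$\ZZ/n\ZZ$. It also follows that, up to powers of $h$, each automorphism of $\bar\Gamma$ comes
from a unique homeomorphism of the orbit space induced by a lifted orbital equivalence,
namely the one given by the geodesic flow. This homeomorphism lies in $\widehat G(Y)$ exactly
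when it normalizes $\iota(\pi)$. So the image of $G$ is the stabilizer of $\iota(\pi)$.
\end{proof}

For a lifted geodesic flow, a generator of the fundamental group of its component is obtained
by rotating the fibers of $M$ through $1/n$ of a full turn. Indeed, this loop changes the
marking by $h^{\pm1}$, which acts on the orbit space as $\zeta^{\pm2}$.

\begin{remark}
Bowden and Massoni \cite{BM} approximate an orbital equivalence by diffeomorphisms that
almost preserve the weak foliations, and deduce a homotopy through projectively Anosov flows.
We do not use their theorem. Expansion and contraction are retained here for two reasons. The
errors in Lemma \ref{le:equations} are small in the norm $\|\cdot\|_t$, which is the norm
seen by the interpolated flow. And the rates $\rho,\rho'$ in Proposition \ref{pro:estimate}
are convex combinations of rates of the two given flows.
\end{remark}

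\begin{remark}
Two questions are left open. For a non-transitive flow, Theorem \ref{th:main} identifies the
fundamental group of the component with $Z(X)$, but we have not computed this group. Also,
the interpolated flows need not preserve a volume or a contact form when the given ones do.
So our argument does not determine the homotopy type of the spaces of volume preserving or
contact Anosov flows.
\end{remark}

{\footnotesize
\begin{thebibliography}{LMM}

\bibitem[As]{As} M. Asaoka, {\em On invariant volumes of codimension-one Anosov flows},
Invent. Math. {\bf 174} (2008) 435--462.

\bibitem[Ba]{Ba} T. Barbot, {\em Caract\'erisation des flots d'Anosov en dimension $3$ par
leurs feuilletages faibles}, Ergod. Th. Dynam. Sys. {\bf 15} (1995) 247--270.

\bibitem[BF]{BF} T. Barbot, S. Fenley, {\em Orbital equivalence classes of finite coverings
of geodesic flows}, arXiv:2205.02495.

\bibitem[BG]{BG} T. Barthelm\'e, A. Gogolev, {\em A note on self orbit equivalences of Anosov
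flows and bundles with fiberwise Anosov flows}, Math. Res. Lett. {\bf 26} (2019) 711--728.

\bibitem[BM]{BM} J. Bowden, T. Massoni, {\em Topological invariance of Liouville structures
for taut fibrations}, preprint (2025).

\bibitem[FG]{FG} F. T. Farrell, A. Gogolev, {\em The space of Anosov diffeomorphisms},
J. London Math. Soc. {\bf 89} (2014) 383--396.

\bibitem[Fe]{Fe} S. Fenley, {\em Anosov flows in $3$-manifolds}, Ann. of Math. {\bf 139}
(1994) 79--115.

\bibitem[FH]{FH} T. Fisher, B. Hasselblatt, {\em Hyperbolic flows}, Zurich Lectures in
Advanced Mathematics, EMS, 2019.

\bibitem[Ga]{Ga} D. Gabai, {\em The Smale conjecture for hyperbolic $3$-manifolds},
J. Differential Geom. {\bf 58} (2001) 113--149.

\bibitem[Gh]{Gh} E. Ghys, {\em Flots d'Anosov sur les $3$-vari\'et\'es fibr\'ees en cercles},
Ergod. Th. Dynam. Sys. {\bf 4} (1984) 67--80.

\bibitem[Ha1]{Ha1} A. Hatcher, {\em Homeomorphisms of sufficiently large $P^2$-irreducible
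$3$-manifolds}, Topology {\bf 15} (1976) 343--347.

\bibitem[Ha2]{Ha2} A. Hatcher, {\em A proof of the Smale conjecture}, Ann. of Math.
{\bf 117} (1983) 553--607.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, {\em Invariant manifolds}, Lecture Notes in
Math. {\bf 583}, Springer, 1977.

\bibitem[Ho]{Ho} S. Hozoori, {\em Symplectic geometry of Anosov flows in dimension three and
bi-contact topology}, Adv. Math. {\bf 450} (2024).

\bibitem[Iv]{Iv} N. Ivanov, {\em Groups of diffeomorphisms of Waldhausen manifolds},
Zap. Nau\v cn. Sem. LOMI {\bf 66} (1976) 172--176.

\bibitem[Le]{Le} J. Lewowicz, {\em Lyapunov functions and topological stability},
J. Differential Equations {\bf 38} (1980) 192--209.

\bibitem[LMM]{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on, {\em Canonical perturbation
theory of Anosov systems and regularity results for the Livsic cohomology equation},
Ann. of Math. {\bf 123} (1986) 537--611.

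\bibitem[Mas]{Mas} T. Massoni, {\em Anosov flows and Liouville pairs in dimension three},
Algebr. Geom. Topol. {\bf 25} (2025).

\bibitem[Mat]{Mat} S. Matsumoto, {\em The space of (contact) Anosov flows on $3$-manifolds},
J. Math. Sci. Univ. Tokyo {\bf 20} (2013) 445--460.

\bibitem[MS]{MS} D. McCullough, T. Soma, {\em The Smale conjecture for Seifert fibered spaces
with hyperbolic base orbifold}, J. Differential Geom. {\bf 93} (2013) 327--353.

\bibitem[Mi]{Mi} Y. Mitsumatsu, {\em Anosov flows and non-Stein symplectic manifolds},
Ann. Inst. Fourier {\bf 45} (1995) 1407--1421.

\bibitem[Pa]{Pa} R. Palais, {\em Homotopy theory of infinite dimensional manifolds},
Topology {\bf 5} (1966) 1--16.

\bibitem[Po]{Po} R. Potrie, {\em Anosov flows in dimension $3$: an outside look},
J. Fixed Point Theory Appl. {\bf 27} (2025).

\bibitem[Wo]{Wo} M. Wojtkowski, {\em Magnetic flows and Gaussian thermostats on manifolds of
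negative curvature}, Fund. Math. {\bf 163} (2000) 177--191.

\end{thebibliography}
}

\end{document}
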